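\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Loss of long-range order in B\'enard convection]
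{Loss of long-range order in B\'enard convection with random forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 60H15, 76R10; Secondary 35R60, 60H07, 82C31}

\keywords{Boussinesq equations, B\'enard convection, stochastic PDEs,
Mermin--Wagner theorem, decay of correlations, large aspect ratio}

\begin{abstract}
The two-dimensional Boussinesq equations between stress-free plates are
driven by a horizontally homogeneous, non-degenerate noise which is white in
time. For all Rayleigh and Prandtl numbers, and uniformly in the aspect ratio,
correlations at non-zero horizontal wave numbers are shown to decay at least
algebraically. Thus an arbitrarily weak noise melts every array of convection
rolls, and in the limit of an infinite layer there is almost surely no Bragg
peak. This is a Mermin--Wagner theorem, with a bound of McBryan--Spencer type,
for a fluid far from equilibrium. The proof is based on a stochastic controlled
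equation which shifts the pattern in a large space-time region.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A small random forcing can have a large effect on a system which is observed
for a long time or over a long distance. B\'enard convection is a classical
test case. When a fluid layer is heated from below strongly enough, the
deterministic Boussinesq equations have spatially periodic solutions, the
convection rolls \cite{CH,MW}. They break the translation symmetry of the
layer, and their appearance is often compared with a phase transition. Since
the work of Graham \cite{Graham}, physicists have asked whether this order
survives fluctuations in a wide layer; see \cite{HS,CH}. With one extended
direction the expected answer is no. The supporting arguments use amplitude or
phase equations, and so they concern the vicinity of the onset or of a stable
pattern.

The rigorous theory of the stochastic Boussinesq equations deals with a cell of
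fixed size. Duan and Millet \cite{DM} proved a large deviation principle on
finite time intervals, later extended to a class of hydrodynamical systems in
\cite{CM}. Unique ergodicity was obtained in \cite{FGRT,FGRW}, large deviations
of occupation measures in \cite{WHZ}, and a lower bound on the heat transport
at infinite Prandtl number in \cite{FP}. These results do not decide the
question of order. For instance, a unique invariant measure in a periodic cell
with homogeneous noise is translation invariant, but it could still describe a
rigid array of rolls with a uniformly distributed phase. One needs estimates
which do not depend on the width of the cell. In extended domains, the available
results for related equations include existence of invariant measures
\cite{EH,Rougemont}, approximation by modulation equations \cite{BHP}, and the
description of invariant measures of gradient systems \cite{BDV}.

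In thermal equilibrium, continuous symmetries in low dimension are governed by
the theorem of Mermin and Wagner \cite{MerminWagner}. It applies to crystals
\cite{Mermin,FroPf}, and McBryan and Spencer \cite{MS} strengthened it to an
algebraic decay of correlations for plane rotators. The proofs compare the
energy of a configuration with that of a slowly deformed one. Convection has no
Gibbs description, and out of equilibrium the conclusion of the theorem may fail
\cite{TT}. Nor can one rely on a general uniqueness principle for noisy
one-dimensional systems, in view of the example of G\'acs \cite{Gacs}. The closest
results known to us are those of Mountford \cite{Mountford} and of Ram\'{\i}rez
and Varadhan \cite{RV}, who exclude the breaking of \emph{time} translation
symmetry for one-dimensional particle systems with bounded rates.

In the present paper we answer the question for the full two-dimensional
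equations between stress-free plates, with no restriction on the Rayleigh number,
the Prandtl number or the aspect ratio $l$. Let $\sqrt\e\in(0,1]$ be the
amplitude of the noise, and let $F_x(\phi_T)$ be a local observable of the
solution at position $x$ and time $T$. We prove that for $k>0$ and $1\le r\le l$,
\[
\E\sup_{|p|\ge k}\Big|\frac1r\int_0^r e^{-ipx}F_x(\phi_T)\,dx\Big|^4
\le \bar C\,\big(1+\min(r,T)\big)^{-\gamma},\qquad
\gamma=\frac14\,\frac{\e k^2}{K+\e k^2},
\]
where $K$ and $\bar C$ do not depend on $l$. For steady rolls without noise, the
left-hand side does not tend to zero. The estimate follows from a bound on
correlations of all orders (Theorem \ref{main}). It holds for every stationary
solution, and also for the solution issued from a perfect array of rolls. To our
knowledge, it is the first proof that noise destroys long-range order for the
equations of a viscous fluid.

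The method treats the law of the trajectory as a field in two dimensions, one of
space and one of time. Shifting the pattern in a region of diameter $s$ requires
a deformation with gradient $1/s$ on an area $s^2$. Its cost should therefore be
bounded in $s$, as in \cite{FroPf,RV}. Girsanov's theorem cannot be applied to
the deformed solution, because a stretching of space changes the covariance of
the noise. We deform the underlying white noise by an orthogonal transformation
instead, and we correct the remaining error by a control. The resulting
integration by parts formula is of the type introduced by Bismut \cite{Bismut},
with a rotation term as in \cite{Driver}. The use of a control that only
approximates the desired variation comes from Hairer and Mattingly \cite{HM}.
Since the solution is not bounded uniformly in $l$, no fixed set of determining
modes \cite{FoPr} is at hand. The strength and resolution of our feedback vary
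from point to point, and its cost is estimated through local moment bounds.
These use the algebraic weights of Zelik \cite{Zelik,AZ}.

A bounded cost at each scale gives a logarithmic rate. To reach a power law we
show that, at each time scale, the conditional expectation of an oscillating
observable loses a fixed fraction of its size. This step is a martingale analogue
of Widman's hole-filling argument \cite{Widman}. It replaces the complex
rotations of \cite{MS}, which are not available here. Note that the noise is
additive and that we use the vorticity equation. The no-slip plates and the
multiplicative noise of \cite{DM} are not covered.

The model and the assumptions are given in \S\ref{s2}. A priori estimates, uniform
in the aspect ratio, are proved in \S\ref{s3}. The control is constructed in
\S\ref{s4}, and the decay of correlations and its consequences are established
in \S\ref{s5}.

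\section{Mathematical formulation}\label{s2}

Let $S=\R\times(0,1)$, with coordinates $X=(x,z)$. Fix $l\ge1$ and set
$D=(0,l)\times(0,1)$. Unless otherwise stated, fields on $S$ are $l$-periodic
in $x$. The velocity $u=(u_1,u_2)$, the pressure $P$ and the deviation $\theta$
of the temperature from the profile $1-z$ satisfy
\begin{align*}
\p_tu+u\cdot\nabla u-\nu\Delta u+\nabla P&=(0,\theta)+\sqrt\e\,n_1,
\qquad\nabla\cdot u=0,\\
\p_t\theta+u\cdot\nabla\theta-u_2-\kappa\Delta\theta&=\sqrt\e\,n_2,
\end{align*}
with
\[
u_2=\p_zu_1=\theta=0\quad\text{on }z=0\text{ and }z=1,\qquad\int_Du_1=0 .
\]
Here $\nu,\kappa>0$ are arbitrary and $0<\e\le1$. The Rayleigh number is
$1/(\nu\kappa)$ and the Prandtl number is $\nu/\kappa$. We write
$\mu=\min(\nu,\kappa)$.

The vorticity $\om=\p_xu_2-\p_zu_1$ vanishes on the plates. It determines the
velocity by $u=U\om:=(-\p_z\psi,\p_x\psi)$, where $\Delta\psi=\om$ and $\psi=0$
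on the plates. Let $H=L^2(D)^2$, with scalar product $(\cdot,\cdot)$ and norm
$|\cdot|_H$. Let $V$ be the space of periodic pairs of class $H^1$ which vanish
on the plates. For $\phi=(\om,\theta)$ and $\rho=(\rho_1,\rho_2)$, set
\[
A\phi=-(\nu\Delta\om,\kappa\Delta\theta),\qquad
B(\phi,\rho)=(U\om)\cdot\nabla\rho,\qquad
R\phi=-\big(\p_x\theta,(U\om)_2\big).
\]
The system which we study is
\begin{equation}\label{Benard}
d\phi+[A\phi+B(\phi,\phi)+R\phi]\,dt=\sqrt\e\,G\,dW .
\end{equation}
Here $W=(W^1,W^2)$ is a cylindrical Wiener process on $H$ and $G=(G_1,G_2)$, so
that $n_1=UG_1\dot W^1$ and $n_2=G_2\dot W^2$. The noise is horizontally
homogeneous: there are real functions $g_{i,n}\in H^2(\R)$, independent of $l$,
such that
\[
G_i\big(f(x)\sin n\pi z\big)=(g_{i,n}*f)(x)\,\sin n\pi z,\qquad i=1,2,\quad n\ge1 .
\]
Set $\jb x=(1+x^2)^{1/2}$ and $\hat g(p)=\int e^{-ipx}g(x)\,dx$.

\medskip\noindent\textbf{Assumption A:} There exist an integer $N\ge1$ and
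$c_0>0$ such that

\smallskip\noindent
{\bf(A.1)} $\displaystyle\sum_{i,n}\int_\R\jb x^6
\big(n^2|g_{i,n}|^2+|g_{i,n}'|^2+|g_{i,n}''|^2\big)\,dx<\infty$;

\smallskip\noindent
{\bf(A.2)} $|\hat g_{i,n}(p)|\ge c_0\,(p^2+n^2)^{-N/2}$ for all $i$, $n$ and
$p\in\R$.

\medskip
For example, $G_1=G_2=(-\Delta)^{-N/2}$ with $N\ge4$ satisfies Assumption A.
This assumption is in force throughout the paper.

After odd reflection in $z$, \eqref{Benard} is the vorticity form of the
Boussinesq system on a torus. For fixed $l$ its well-posedness is classical; see
\cite{CM,FGRT}, and \cite[Chapter 2]{KS} for the regularity argument. For a
$V$-valued initial datum $\phi_0$ independent of $W$ there is a pathwise unique
solution. It belongs a.s.\ to $C([0,T];V)\cap L^2(0,T;H^2(D)^2)$ for every $T$,
and it is a Markov process. We let $(\cF_t)$ be the completed filtration
generated by $\phi_0$ and $W$. The equation and the law of the noise are
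invariant under the translations $\tau_a\phi=\phi(\cdot+a,\cdot)$.

The letters $C$ and $c$ denote positive constants which depend only on $\nu$,
$\kappa$ and the kernels $g_{i,n}$, and $C_q$ may also depend on $q$.
\emph{They depend neither on $l$ nor on $\e$.}

We use local norms. For $a\in\R$, let $I_a=(a-1,a+1)\times(0,1)$ and
\begin{gather*}
\vp_a(x)=\jb{x-a}^{-2},\qquad |f|_a^2=\int_S\vp_a|f|^2,\\
m_t(a)=1+|\nabla\phi_t|_a^2,\qquad \cM_q(t)=\sup_{a\in\R}\E\,m_t(a)^q .
\end{gather*}
Note that $|\vp_a'|\le\vp_a$ and $|\vp_a''|\le2\vp_a$. A positive function $w$ on
$\R$ is called \emph{temperate} if $w(x)\le C\jb{x-y}^Cw(y)$ for all $x,y$. The
functions $\vp_a$ and $m_t$ are temperate, and so are products of temperate
functions. For such $w$ we freely use
\begin{equation}\label{temp}
\int_Sw|f|^2\asymp\int_\R w(a)\|f\|^2_{L^2(I_a)}\,da,\qquad
\int_\R e^{-|x-y|}w(y)\,dy\le Cw(x).
\end{equation}

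The Dirichlet Green function of $\Delta$ in $S$ is
\[
\frac1{4\pi}\log\frac{\cosh\pi(x-y)-\cos\pi(z-z')}{\cosh\pi(x-y)-\cos\pi(z+z')},
\qquad X=(x,z),\quad Y=(y,z').
\]
Hence $U$ is an integral operator on $S$ whose kernel satisfies
\begin{equation}\label{kernel}
|U(X,Y)|\le C\,e^{-2|x-y|}\,|X-Y|^{-1}.
\end{equation}
The H\"older and Young inequalities give
\begin{equation}\label{BS}
|Uf(X)|\le C\int_\R e^{-|x-y|}\|f\|_{L^4(I_y)}\,dy,\qquad
\|Uf\|_{L^4(I_a)}^2\le C\int_Se^{-|a-y|}|f(Y)|^2\,dY .
\end{equation}
By the Poincar\'e and Sobolev inequalities, we deduce
\begin{equation}\label{mbound}
|\phi_t|_x^2+\|\phi_t\|^2_{L^4(I_x)}+|u_t(x,z)|^2\le C\,m_t(x).
\end{equation}

Finally, let $(e_j)$ be an orthonormal basis of $H$. Suppose that an operator
$\Pi$ acts on the coefficient of $\sin n\pi z$ in the $i$-th component through a
kernel $\pi_{i,n}(x,y)$, $y\in\R$. Periodize this kernel in $y$. Parseval's
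identity, Schwarz's inequality and the bound $\sum_{j\in\mathbb Z}\jb{y+jl}^{-2}\le C$
yield
\begin{equation}\label{HS}
\sum_j|\Pi e_j(X)|^2\le C\sum_{i,n}\int_\R\jb{x-y}^2|\pi_{i,n}(x,y)|^2\,dy .
\end{equation}
The same computation and (A.1) show that
\begin{equation}\label{variance}
\sum_j\big(|Ge_j(X)|^2+|\nabla Ge_j(X)|^2+|\p_x^2Ge_j(X)|^2\big)\le C,\qquad X\in S .
\end{equation}

\section{A priori estimates}\label{s3}

The aim of this section is to bound local moments of the solution, and to show
that the bounds forget the initial condition.

\begin{theorem}[A priori bounds]\label{apriori}
For every integer $q\ge1$ and every $t\ge0$,
\[
\cM_q(t)\le C_q\big(1+e^{-ct}\cM_{6q}(0)\big).
\]
\end{theorem}

\begin{remark}\label{stationary}
Invariant probability measures on $V$ exist by the Krylov--Bogoliubov argument.
If $\phi_0$ is distributed according to any of them, then $\cM_q(0)\le C_q$ for
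all $q$. Indeed, the theorem gives $\limsup_t\E\min(n,m_t(a)^q)\le C_q$ for each
deterministic initial datum. It suffices to integrate with respect to the
invariant measure and to let $n\to\infty$.
\end{remark}

The proof relies on two lemmas. The first one is a form of Gronwall's lemma.

\begin{lemma}\label{Gronwall}
Let $Y\ge0$ be a continuous semimartingale and let $\cQ\ge0$ be progressively
measurable. Suppose that $dY\le(-Y+\cQ)\,dt+dM$, where $M$ is the local
martingale part of $Y$, and that $d\langle M\rangle\le CY\cQ\,dt$. Then, for every
integer $q\ge1$,
\[
\E Y_t^q\le e^{-t/2}\,\E Y_0^q+C_q\int_0^te^{-(t-r)/2}\,\E\cQ_r^q\,dr .
\]
\end{lemma}

\begin{proof}
By It\^o's formula and Young's inequality, the drift of $Y^q$ is at most
$-qY^q+C_qY^{q-1}\cQ\le-\frac12Y^q+C_q\cQ^q$. Localization and Fatou's lemma
conclude the proof.
\end{proof}

\begin{lemma}\label{L4}
For every integer $q\ge1$ and every $t\ge0$,
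\[
\sup_a\E\|\phi_t\|_{L^4(I_a)}^{2q}\le
C_q\Big(1+e^{-ct}\sup_a\E\|\phi_0\|_{L^4(I_a)}^{4q}\Big).
\]
\end{lemma}

\begin{proof}
By translation, it is enough to consider $I_0$ on the left-hand side.

\smallskip\noindent\textbf{Step 1: A weighted inequality.}
For $L\ge1$, let $w=\jb{x/L}^{-4}$. Then
\[
|w'|\le4L^{-1}\jb{x/L}^{-1}w,\qquad|w''|\le20L^{-2}w,\qquad\int_Sw\le CL .
\]
The total temperature $\theta+1-z$ solves a forced transport-diffusion equation.
Let $\Theta$ denote the distance from $\theta+1-z$ to the interval $[0,1]$. Then
$\Theta=0$ on the plates and $\Theta\le|\theta|\le1+\Theta$. Since the fourth power
of the distance to $[0,1]$ is of class $C^2$, It\^o's formula and \eqref{variance}
give
\begin{align*}
d\!\int_Sw\om^4&\le\int_S\Big[(w'u_1+\nu w'')\om^4-12\nu w\om^2|\nabla\om|^2
+4w\om^3\p_x\theta+Cw\om^2\Big]dt+dM^1,\\
d\!\int_Sw\Theta^4&\le\int_S\Big[(w'u_1+\kappa w'')\Theta^4
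-12\kappa w\Theta^2|\nabla\Theta|^2+Cw\Theta^2\Big]dt+dM^2 .
\end{align*}
For $f=\om$ or $\Theta$, Poincar\'e's inequality in $z$ applied to $f^2$ yields
$\int wf^4\le\int wf^2|\nabla f|^2$. Integration by parts and Young's inequality
imply
\[
4\int_Sw\om^3\p_x\theta\le6\nu\int_Sw\om^2|\nabla\om|^2+\nu\int_Sw\om^4
+C\int_Sw(1+\Theta^4).
\]
Set $Y_L=\int_Sw(\om^4+\Lambda_0\Theta^4)$, where the constant $\Lambda_0\ge1$ is
large enough to absorb the last term in $\Theta^4$. Since
$\|\om\|_{L^4(I_y)}\le CY_L^{1/4}\jb{y/L}$, \eqref{BS} gives
$|u|\le CY_L^{1/4}\jb{x/L}$. Hence $|w'u_1|\le CL^{-1}Y_L^{1/4}w$. Thus there are
constants $c_1>0$ and $L_0$ such that for $L\ge L_0$,
\begin{equation}\label{YL}
dY_L\le\big(-2c_1Y_L+CL+CL^{-1}Y_L^{5/4}\big)\,dt+dM .
\end{equation}
Furthermore, \eqref{variance} and the Minkowski and H\"older inequalities imply
\[
d\langle M\rangle\le C\Big(\int_Sw(|\om|^3+\Theta^3)\Big)^2dt
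\le CL^{1/2}Y_L^{3/2}\,dt .
\]

\smallskip\noindent\textbf{Step 2: Halving the scale.}
Choose $\delta>0$ so that the cubic contribution $CL^{-1}Y_L^{5/4}$ in \eqref{YL}
is at most $c_1Y_L$ whenever $Y_L\le(\delta L)^4$. Let $\tau$ be the first time
when $Y_L\ge(\delta L)^4$. Define $t_*$ by $e^{-c_1t_*}=1/48$, and set
$b=\frac13(\delta L/4)^4$. Up to time $\tau$ we have
$d\langle M\rangle\le CL^{13/2}dt$. The exponential martingale inequality shows
that, outside an event of probability at most $2e^{-cL^{3/2}}$,
\[
\sup_{t\le t_*\wedge\tau}\Big|\int_0^te^{c_1r}dM_r\Big|\le b .
\]
In that case, after increasing $L_0$, \eqref{YL} yields
$Y_L(t)\le e^{-c_1t}Y_L(0)+2b$ for $t\le t_*\wedge\tau$. If moreover
$Y_L(0)\le(\delta L/2)^4$, it follows that $\tau>t_*$ and $Y_L(t_*)\le3b$. Since
$Y_{L/2}\le Y_L$, we have proved that, outside the exceptional event,
\[
Y_L(0)\le\Big(\frac{\delta L}2\Big)^4\quad\Longrightarrow\quad
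\sup_{t\le t_*}Y_L(t)\le(\delta L)^4\quad\text{and}\quad
Y_{L/2}(t_*)\le\Big(\frac{\delta(L/2)}2\Big)^4 .
\]

\smallskip\noindent\textbf{Step 3: Iteration.}
Let $nt_*\le t<(n+1)t_*$ and $L\ge L_0$. Apply Step 2 on consecutive intervals of
length $t_*$, with the scales $2^nL,2^{n-1}L,\dots,L$. We obtain
\[
\PP\big(Y_L(t)>(\delta L)^4\big)\le Ce^{-cL}
+\PP\big(Y_{2^nL}(0)>(\delta2^nL/2)^4\big).
\]
Let $\mathcal N=\sup_a\E\|\phi_0\|^{4q}_{L^4(I_a)}$. Minkowski's inequality gives
$\E Y_L(0)^q\le C_qL^q\mathcal N$ for every $L\ge1$. As
$\|\phi_t\|^4_{L^4(I_0)}\le C(1+Y_L(t))$, Markov's inequality implies
\[
\PP\big(\|\phi_t\|_{L^4(I_0)}>CL\big)\le Ce^{-cL}+C_q(2^nL)^{-3q}\mathcal N .
\]
Integrating against $L^{2q-1}dL$ over $[L_0,\infty)$ completes the proof.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{apriori}.}
Set $\tilde m(x)=1+\int_\R\vp_x(y)\|\om\|^2_{L^4(I_y)}dy$. Then
$|\tilde m'|\le\tilde m$, and $|u|^2\le C\tilde m$ by \eqref{BS}. Hence
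$f=-B(\phi,\phi)-R\phi$ satisfies $|f|^2\le C\tilde m(1+|\nabla\phi|^2)$. By It\^o's
formula and \eqref{variance}, the drift of $Y=|\nabla\phi|_a^2$ is at most
\[
-2\int_S(\vp_a\Delta\phi+\vp_a'\p_x\phi)\cdot(f-A\phi)+C
\le-Y-\mu|\Delta\phi|_a^2+C\int_S\vp_a\tilde m\,(1+|\nabla\phi|^2).
\]
Its martingale part satisfies $d\langle M\rangle\le CY\,dt$. We integrate by parts
and use $|(\vp_a\tilde m)'|\le2\vp_a\tilde m$ to obtain
\[
\frac12\int_S\vp_a\tilde m|\nabla\phi|^2\le
|\Delta\phi|_a\Big(\int_S\vp_a\tilde m^2|\phi|^2\Big)^{1/2}
+2\int_S\vp_a\tilde m|\phi|^2 .
\]
Therefore Lemma \ref{Gronwall} applies with
$\cQ=C\int_S\vp_a\tilde m^2(1+|\phi|^2)$. Finally, the Minkowski and H\"older
inequalities, Lemma \ref{L4} and \eqref{mbound} give
\[
\E\cQ_t^q\le C_q\Big(1+\sup_y\E\|\phi_t\|^{6q}_{L^4(I_y)}\Big)
\le C_q\big(1+e^{-ct}\cM_{6q}(0)\big).
\]
This proves the theorem, after decreasing $c$ if necessary. \hfill$\Box$

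\section{The controlled linearized equation}\label{s4}

From now on we assume that
\begin{equation}\label{init}
\cM_q(0)<\infty\qquad\text{for every }q\ge1 .
\end{equation}
This holds for deterministic data in $V$ and for stationary solutions. We denote
by $\bar C$ constants which may depend, in addition to $\nu$, $\kappa$ and the
kernels, on $\e$, on the order of the moment considered, and on upper bounds for
finitely many of the numbers $\cM_q(0)$. They never depend on $l$, on time, or on
the scale $s$ introduced below. By Theorem \ref{apriori},
$\sup_t\cM_q(t)\le\bar C$.

The linearization of \eqref{Benard} along the solution is
\[
\cL_t\rho=-A\rho-B(\phi_t,\rho)-B(\rho,\phi_t)-R\rho .
\]
Let $\alpha(t,x)$ be a smooth deterministic function, $l$-periodic in $x$. Primes
denote derivatives in $x$. The operator $\cD_t=\alpha\,\p_x+\frac12\alpha'$
generates a group $e^{\lambda\cD_t}$ of orthogonal transformations of $H$, induced
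by the flow of the vector field $\alpha(t,\cdot)$. Taking adjoints and using (A.1),
we see that $G\cD_t$ and $G\cD_t^2$ extend to Hilbert--Schmidt operators. Given a
predictable $H$-valued process $h$, consider the controlled equation
\begin{equation}\label{eta}
d\eta=\cL_t\eta\,dt+\sqrt\e\,G\cD_t\,dW+\sqrt\e\,Gh\,dt,\qquad\eta_{t_0}=0 .
\end{equation}

\begin{lemma}[Integration by parts]\label{IBP}
Let $0\le t_0<T$ and $\E\big(\int_{t_0}^T|h|_H^2dt\big)^2<\infty$. Let
$\Phi\in C^1(H)$ be such that $\Phi$ and its derivative have polynomial growth.
Then a.s.
\[
\E\big[D\Phi(\phi_T)\eta_T\,\big|\,\cF_{t_0}\big]
=\E\Big[\Phi(\phi_T)\int_{t_0}^T(h,dW)\,\Big|\,\cF_{t_0}\Big].
\]
\end{lemma}

\begin{proof}
By conditioning we may suppose that $t_0=0$ and that $\phi_0$ is deterministic.
In this proof only, constants may depend on all the data, including $l$ and $T$.
We have $(B(\phi,\rho),\rho)=0$. By \eqref{BS} and Ladyzhenskaya's inequality,
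$|(B(\rho,\phi),\rho)|\le C|\nabla\phi|_H|\rho|_H^{3/2}|\nabla\rho|_H^{1/2}$. Hence
\begin{equation}\label{Gamma}
2(\cL_t\rho,\rho)\le-\mu|\nabla\rho|_H^2+\Gamma_t|\rho|_H^2,\qquad
\Gamma_t=C\big(1+|\nabla\phi_t|_H^{4/3}\big).
\end{equation}
It\^o's formula gives
$d|\phi|_H^2+\mu|\nabla\phi|_H^2dt\le C(1+|\phi|_H^2)dt+dM$, with
$d\langle M\rangle\le C|\phi|_H^2dt$. If $\tilde M=\int_0^\cdot e^{-2Ct}dM$, we deduce
\[
\mu\int_0^Te^{-2Ct}|\nabla\phi|_H^2\,dt\le
|\phi_0|_H^2+1+\tilde M_T-\langle\tilde M\rangle_T .
\]
The exponential of the right-hand side is integrable. Since $4/3<2$, it follows
that $\exp\int_0^T\Gamma_tdt$ has moments of all orders.

Suppose first that $h$ is bounded. For $|\lambda|\le1$, let $\phi^\lambda$ be the
solution of \eqref{Benard} with the same initial datum and with the noise
$dW^\lambda=e^{\lambda\cD_t}(dW+\lambda h\,dt)$. By the theorems of Girsanov and
L\'evy, $W^\lambda$ is a cylindrical Wiener process under $\mathcal E_\lambda\PP$,
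where
\[
\mathcal E_\lambda=\exp\Big(-\lambda\int_0^T(h,dW)-\frac{\lambda^2}2\int_0^T|h|_H^2dt\Big).
\]
Thus $\E[\Phi(\phi_T^\lambda)\mathcal E_\lambda]=\E\,\Phi(\phi_T)$. The difference
$\xi=\phi^\lambda-\phi$ satisfies
\[
d\xi=[\cL_t\xi-B(\xi,\xi)]\,dt+\sqrt\e\,G(e^{\lambda\cD_t}-1)\,dW
+\lambda\sqrt\e\,Ge^{\lambda\cD_t}h\,dt .
\]
Apply It\^o's formula to $|\xi_t|_H^2\exp(-\int_0^t\Gamma)$. Then \eqref{Gamma} and
the Burkholder--Davis--Gundy and H\"older inequalities show that
\[
\sup_{t\le T}|\xi_t|_H^2+\int_0^T|\nabla\xi|_H^2\,dt=O(\lambda^2)
\quad\text{in }L^q(\Omega),\qquad q<\infty .
\]
Next, $\xi-\lambda\eta$ solves a linear equation with the same operator $\cL_t$. Its
forcing terms are $-B(\xi,\xi)\,dt$, where
$\|B(\xi,\xi)\|_{V'}\le C|\xi|_H|\nabla\xi|_H$, and
\[
\sqrt\e\,G(e^{\lambda\cD_t}-1-\lambda\cD_t)\,dW
+\lambda\sqrt\e\,G(e^{\lambda\cD_t}-1)h\,dt .
\]
The last two coefficients are $O(\lambda^2)$, in the Hilbert--Schmidt norm and in
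$H$ respectively. The same estimate now gives
$|\xi_T-\lambda\eta_T|_H=O(\lambda^2)$ in every $L^q(\Omega)$. We may therefore
differentiate $\E[\Phi(\phi_T^\lambda)\mathcal E_\lambda]$ at $\lambda=0$, which
yields the formula.

For general $h$, use $h^n=h1_{\{|h|_H\le n\}}$. We have $h^n\to h$ in
$L^4(\Omega;L^2(0,T;H))$. Hence \eqref{Gamma} shows that the corresponding solutions
of \eqref{eta} converge at time $T$ in $L^2(\Omega;H)$.
\end{proof}

We now define the feedback. Fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and
set $\chi_b=\chi(\cdot-b)$. For $\lambda\ge1$, let $J_\lambda$ be convolution with a
smooth radial probability density, rescaled to the disc of radius $1/\lambda$. It
acts on the odd, $2$-periodic extension in $z$. For $f\in H_0^1(S)$,
\begin{equation}\label{moll}
\|J_\lambda f-f\|_{L^2(S)}\le\lambda^{-1}\|\nabla f\|_{L^2(S)},\qquad
\|J_\lambda f\|_{H^N(S)}\le C\lambda^N\|f\|_{L^2(S)} .
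\end{equation}
Given a constant $\Lambda\ge1$, set
\[
\cK_t\rho=\int_\R\lambda_b\,\chi_b\,J_{\lambda_b}(\chi_b\rho)\,db,\qquad
\lambda_b=\Lambda\,m_t(b).
\]
This is an adapted family of bounded operators on $H$.

\begin{lemma}\label{feedback}
One can choose $\Lambda$, depending only on $\nu$ and $\kappa$, so that for all
$\rho\in V$ and $a\in\R$,
\begin{align}
2\int_S\vp_a\,\rho\cdot(\cL_t-\cK_t)\rho&\le-\frac\mu2|\nabla\rho|_a^2-2|\rho|_a^2,
\label{coercive}\\
|G^{-1}\cK_t\rho|_H^2&\le C\int_0^lm_t(b)^{2N+2}\,|\rho|_b^2\,db .\label{cost}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $t$. Integration by parts and \eqref{mbound} give
\begin{gather*}
-2\int_S\vp_a\rho\cdot A\rho\le-2\mu|\nabla\rho|_a^2+C|\rho|_a^2,\\
-2\int_S\vp_a\rho\cdot B(\phi,\rho)=\int_S\vp_a'u_1|\rho|^2\le C\int_S\vp_am|\rho|^2 .
\end{gather*}
By \eqref{temp} and \eqref{BS}, $|R\rho|_a\le C(|\nabla\rho|_a+|\rho|_a)$. For the
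remaining term of $\cL$ we use H\"older's inequality on each $I_b$, and then
\eqref{BS} and \eqref{temp}:
\begin{align*}
2\Big|\int_S\vp_a\rho\cdot B(\rho,\phi)\Big|
&\le C\int_\R\vp_a(b)\,m(b)^{1/2}\|U\rho_1\|_{L^4(I_b)}\|\nabla\rho\|_{L^2(I_b)}\,db\\
&\le\frac\mu2|\nabla\rho|_a^2+C\int_S\vp_am|\rho|^2 .
\end{align*}
Altogether,
\[
2\int_S\vp_a\rho\cdot\cL\rho\le-\mu|\nabla\rho|_a^2+C\int_S\vp_am|\rho|^2 .
\]
On the other hand, \eqref{moll} and \eqref{temp} yield
\begin{align*}
\int_S\vp_a\rho\cdot\cK\rho&\ge\int_\R\Big[\lambda_b\int_S\vp_a\chi_b^2|\rho|^2
-\|\vp_a\chi_b\rho\|_{L^2(S)}\|\nabla(\chi_b\rho)\|_{L^2(S)}\Big]db\\
&\ge c\Lambda\int_S\vp_am|\rho|^2-C|\rho|_a\big(|\rho|_a+|\nabla\rho|_a\big),
\end{align*}
with $c$ and $C$ independent of $\Lambda$. Since $m\ge1$, \eqref{coercive} follows
for large $\Lambda$.

The odd extension of $\cK\rho$ is smooth. Hence (A.2) shows that $\cK\rho$ is in the
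range of $G$ and that $|G^{-1}\cK\rho|_H\le C\|\cK\rho\|_{H^N(D)}$. At a point $x$
only the indices $b$ with $|b-x|<1$ contribute to $\cK\rho$. Thus Schwarz's
inequality and \eqref{moll} give \eqref{cost}.
\end{proof}

We can now shift the solution in a region of size $s$. Let
\[
d_l(x)=\frac l\pi\Big|\sin\frac{\pi x}l\Big| .
\]
This function is subadditive and lies between $\frac2\pi\operatorname{dist}(x,l\mathbb Z)$
and $\operatorname{dist}(x,l\mathbb Z)$. Its square is smooth, with
$|(d_l^2)'|\le2d_l$ and $|(d_l^2)''|\le2$. Fix a smooth function
$\vartheta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. For
$1\le s\le T$ and $x_*\in\R$, set
\begin{equation}\label{alpha}
\alpha(t,x)=\vartheta\Big(\frac{16(T-t)^2}{s^2}\Big)\,
\vartheta\Big(\frac{d_l(x-x_*)^2}{s^2}\Big).
\end{equation}
Then $\alpha(t,x)=0$ if $t\le T-s/2$ or if $d_l(x-x_*)\ge2s$, while $\alpha(T,x)=1$
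if $|x-x_*|\le s$.

\begin{prop}[Local translation]\label{control}
Let $\alpha$ be given by \eqref{alpha} and let $t_0=T-s$. There is a control $h$,
satisfying the assumption of Lemma \ref{IBP}, for which the solution of \eqref{eta}
has the form $\eta=\alpha\,\p_x\phi+\rho$ and the following properties hold.

{\rm(i)} For every $q<\infty$ and every $a\in\R$,
$\big\|\,|\rho_T|_a\big\|_{L^q(\Omega)}\le\bar C/s$.

{\rm(ii)} There is a constant $K_0$, depending only on $\nu$, $\kappa$ and the
kernels, such that for every $\cF_{T-s}$-measurable $\cZ\in L^4(\Omega)$,
\[
\E\big[\cZ^2|h_t|_H^2\big]\le\frac{K_0}{\e s}\Big(\E\cZ^2+\frac1s\Big),
\qquad T-s\le t\le T,
\]
provided that $s\ge s_0$. The threshold $s_0$ depends only on an upper bound for
$\E\cZ^4$ and on the same quantities as $\bar C$.
\end{prop}

\begin{proof}
\textbf{Step 1: Definition of the control.}
Let $\zeta=\p_x\phi$. Differentiating \eqref{Benard} gives
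$d\zeta=\cL_t\zeta\,dt+\sqrt\e\,\p_xG\,dW$. Set
\[
f=\cL_t(\alpha\zeta)-\alpha\cL_t\zeta-(\p_t\alpha)\zeta,\qquad
\Pi_t=G\cD_t-\alpha\,\p_xG .
\]
Let $\rho$ be the variational solution of the linear equation
\begin{equation}\label{rho}
d\rho=(\cL_t-\cK_t)\rho\,dt+f\,dt+\sqrt\e\,\Pi_t\,dW,\qquad
\rho_t=0\ \text{ for }t\le T-s/2 .
\end{equation}
It exists by localization, since the coefficients are adapted and $\phi$ is
continuous in $V$. Define $h=-\e^{-1/2}G^{-1}\cK_t\rho$. Adding \eqref{rho} to the
equation for $\alpha\zeta$ shows that $\eta=\alpha\zeta+\rho$ solves \eqref{eta}.

\smallskip\noindent\textbf{Step 2: The forcing terms.}
Let $\beta(x)=(s+d_l(x-x_*))^{-1}$. Then
\begin{equation}\label{beta}
\beta(y)\le(1+|x-y|)\beta(x),\qquad\beta\le\frac1s,\qquad
\int_0^l\beta^2\,dx\le\frac Cs .
\end{equation}
Moreover, $|\p_t\alpha|+|\alpha'|+|\alpha''|\le C\beta$, and therefore
\begin{equation}\label{incr}
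|\alpha(t,y)-\alpha(t,x)|\le C|x-y|\,\jb{x-y}\,\beta(x).
\end{equation}
Put $v=U(\alpha\zeta_1)-\alpha U\zeta_1$. A direct computation gives
\[
f=\operatorname{diag}(\nu,\kappa)\big(2\p_x(\alpha'\zeta)-\alpha''\zeta\big)
-\alpha'u_1\zeta-v\cdot\nabla\phi+(\alpha'\zeta_2,v_2)-(\p_t\alpha)\zeta .
\]
The factor $|x-y|$ in \eqref{incr} cancels the singularity in \eqref{kernel}, so
that $|v|\le C\beta m^{1/2}$. Using \eqref{mbound}, we can write $f=f_0+\p_xf_1$ with
$|f_0|+|f_1|\le C\beta m^{1/2}(1+|\nabla\phi|)$. Hence by \eqref{temp},
\begin{equation}\label{source}
|f_0|_a^2+|f_1|_a^2\le C\cQ^a_t,\qquad
\cQ_t^a:=\int_\R\vp_a\,\beta^2\,m_t^2\,dx .
\end{equation}
After an integration by parts, the kernels of $\Pi_t$ are
\[
\pi_{i,n}(x,y)=g_{i,n}'(x-y)\big(\alpha(t,y)-\alpha(t,x)\big)
-\tfrac12g_{i,n}(x-y)\,\alpha'(t,y).
\]
Thus \eqref{HS}, \eqref{beta}, \eqref{incr} and (A.1) imply
\begin{equation}\label{noise}
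\sum_j|\Pi_te_j|_a^2\le C\int_\R\vp_a\beta^2\,dx\le C\cQ_t^a .
\end{equation}

\smallskip\noindent\textbf{Step 3: Moments.}
By It\^o's formula, \eqref{coercive}, \eqref{source} and \eqref{noise},
\[
d|\rho|_a^2\le\big(-|\rho|_a^2+C\cQ^a\big)\,dt+dM,\qquad
d\langle M\rangle\le C|\rho|_a^2\,\cQ^a\,dt .
\]
Let $\cM_q^*$ be the supremum of $\cM_q(t)$ over $t\in[T-s/2,T]$. Lemma
\ref{Gronwall} and Minkowski's inequality give, for $t\le T$ and integer $q\ge1$,
\begin{equation}\label{rhomom}
\big\|\,|\rho_t|_a^2\big\|_{L^q(\Omega)}\le C_q\,(\cM^*_{2q})^{1/q}\,
(\vp_0*\beta^2)(a).
\end{equation}
Since $\beta\le1/s$, this proves (i). Together with \eqref{cost}, it also shows that
$\sup_t\E|h_t|_H^4<\infty$. Finally, we combine \eqref{cost}, Schwarz's inequality,
\eqref{rhomom} with $q=2$, and \eqref{beta}. This yields
\begin{equation}\label{hmom}
\E|h_t|_H^2\le\frac C\e\,\cM^*_{4N+4}\int_0^l\vp_0*\beta^2\,db
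\le\frac C{\e s}\,\cM^*_{4N+4}.
\end{equation}

\smallskip\noindent\textbf{Step 4: Change of measure.}
Let $\tilde\PP$ have the density $(\cZ^2+s^{-1})/(\E\cZ^2+s^{-1})$ with respect to
$\PP$. This density is $\cF_{T-s}$-measurable, so the increments of $W$ after time
$T-s$ are still those of a cylindrical Wiener process. Hence Theorem \ref{apriori},
started at time $T-s$, and \eqref{hmom} hold under $\tilde\PP$. Denote the
corresponding moments by $\tilde\cM_q$, and let $q=4N+4$. As the density is at most
$1+s\cZ^2$,
\[
\tilde\cM_{6q}(T-s)\le\bar Cs\big(1+(\E\cZ^4)^{1/2}\big).
\]
Theorem \ref{apriori} now gives
\[
\tilde\cM_q^*\le C_q\big(1+e^{-cs/2}\tilde\cM_{6q}(T-s)\big)\le2C_q
\qquad\text{for }s\ge s_0 .
\]
Therefore $\tilde\E|h_t|_H^2\le K_0/(\e s)$, which implies (ii).
\end{proof}

\section{Decay of correlations}\label{s5}

Let $\cX$ be the Hilbert space of all pairs of functions on $S$, periodic or not,
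for which the norm $|\cdot|_0$ is finite. It does not depend on $l$ and it contains
$H$. Note that $|\tau_x\phi|_0=|\phi|_x\le\sqrt2\,\jb x\,|\phi|_0$.

\begin{defn}
An observable is a function $F\in C^1(\cX;\R)$ such that $|F(0)|\le1$ and
$\|DF(\phi)\|\le1$ for all $\phi$. Its translates are $F_x=F\circ\tau_x$.
\end{defn}

Up to a constant factor, every local average of the temperature, of the vorticity
or of the velocity is an observable. So is every smooth function, with bounded
gradient, of finitely many such averages.

To select the non-zero wave numbers, fix an even Schwartz function $\sigma$ with
$\hat\sigma=1$ on $[-\frac12,\frac12]$ and $\hat\sigma=0$ outside $(-1,1)$. For $k>0$
set
\[
\sigma_k(x)=k\sigma(kx),\qquad F^k=F-\int_\R\sigma_k(y)F_y\,dy .
\]
The function $x\mapsto F_x^k(\phi)$ has the same Fourier components as
$x\mapsto F_x(\phi)$ for $|p|\ge k$, and none for $|p|\le k/2$. Furthermore, $F^k$ is
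an observable multiplied by a constant which depends only on $k$.

Fix $T\ge0$, an integer $n\ge0$, observables $F,F^{(1)},\dots,F^{(n)}$ and points
$x_0,\dots,x_n\in\R$. Set
\begin{equation}\label{Xi}
\Xi=\prod_{j=1}^nF^{(j)}_{x_j},\qquad
r=\min\big\{T,\,d_l(x_1-x_0),\dots,d_l(x_n-x_0)\big\},
\end{equation}
with $\Xi=1$ and $r=T$ if $n=0$. In this section $\bar C$ and $s_0$ may also depend on
$n$ and $k$, but not on the observables or on the points. For $0<s\le T$, let
\begin{gather*}
\Phi_x=F_x\,\Xi,\qquad\Psi_s(x)=\E\big[\Phi_x(\phi_T)\,\big|\,\cF_{T-s}\big],\\
v(s,x)=\E\,\Psi_s(x)^2,\qquad
\bar v(s,x)=\frac1{2\sqrt s}\int_0^s\frac{v(t,x)}{\sqrt t}\,dt .
\end{gather*}
Since $\phi_T\in V$, the function $x\mapsto\Phi_x(\phi_T)$ is of class $C^1$. By
\eqref{mbound} and Theorem \ref{apriori}, this function and its derivative have
moments of all orders bounded by $\bar C$. The same is true of $\Psi_s$ and
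$\Psi_s'$. As $v$ is non-increasing in $s$, we have
\begin{equation}\label{vbar}
0\le v\le\bar v\le\bar C,\qquad\bar v-v=-2s\,\p_s\bar v .
\end{equation}

The next proposition is the central estimate. It states that a prediction made a
time $s$ in advance can oscillate in space only if part of the information is lost
at this time scale.

\begin{prop}[Loss of phase]\label{key}
If $s_0\le s\le r/4$ and $|x-x_0|\le s$, then
\[
\E\,\Psi_s'(x)^2\le\frac{\bar C}s+\frac{4K_0}\e\big(\bar v(s,x)-v(s,x)\big).
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{control} with $x_*=x$. Then $\alpha(T,y)=1$ for $|y-x|\le s$.
For $j\ge1$ and $|y-x_j|\le s$ we have $d_l(y-x)\ge4s-2s$, and thus $\alpha(T,y)=0$.
By \eqref{temp} and Theorem \ref{apriori}, the random variables
\[
|(1-\alpha)\p_x\phi_T|_x^2\qquad\text{and}\qquad|\alpha\,\p_x\phi_T|_{x_j}^2
\]
have $L^q(\Omega)$-norms at most $\bar C\int_{|y|\ge s-1}\jb y^{-2}dy\le\bar C/s$.
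Recall that $\p_x[F_x(\phi_T)]=DF_x(\phi_T)\,\p_x\phi_T$. The product rule and
Proposition \ref{control} (i) therefore give
\begin{equation}\label{err}
D\Phi_x(\phi_T)\eta_T=\p_x\big[\Phi_x(\phi_T)\big]+\mathcal R,\qquad
\E\mathcal R^2\le\bar C/s .
\end{equation}

By the martingale representation theorem, there is a predictable $H$-valued process
$Z$ such that $\Phi_x(\phi_T)=\Psi_T(x)+\int_0^T(Z_t,dW_t)$. Thus $v(\cdot,x)$ is
absolutely continuous and $-\p_tv(t,x)=\E|Z_{T-t}|_H^2$.

Let $\cZ=\Psi_s'(x)$. This random variable is $\cF_{T-s}$-measurable and
$\E\cZ^4\le\bar C$. Lemma \ref{IBP}, \eqref{err} and the It\^o isometry imply
\begin{align*}
\E\cZ^2=\E\big[\cZ\,\p_x\Phi_x(\phi_T)\big]
&=\E\Big[\cZ\,\Phi_x(\phi_T)\int_{T-s}^T(h,dW)\Big]-\E[\cZ\mathcal R]\\
&=\int_{T-s}^T\E\big[\cZ\,(Z_t,h_t)\big]\,dt-\E[\cZ\mathcal R].
\end{align*}
Set $b^2=\E\cZ^2+s^{-1}$. Schwarz's inequality and Proposition \ref{control} (ii)
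yield
\[
b^2\le\bar Cs^{-1/2}b+b\Big(\frac{K_0}{\e s}\Big)^{1/2}\int_0^s\sqrt{-\p_tv}\,dt .
\]
Finally, Schwarz's inequality and an integration by parts give
\[
\Big(\int_0^s\sqrt{-\p_tv}\,dt\Big)^2\le2\sqrt s\int_0^s\sqrt t\,(-\p_tv)\,dt
=2s\big(\bar v(s,x)-v(s,x)\big).
\]
Dividing the previous inequality by $b$ and squaring, we conclude the proof.
\end{proof}

We are now in a position to prove the main result.

\begin{theorem}[Decay of correlations]\label{main}
Let $\nu,\kappa>0$ and let Assumption A hold. There is a constant $K$, depending only
on $\nu$, $\kappa$ and the kernels $g_{i,n}$, with the following property. Let
$l\ge1$, $0<\e\le1$ and $k>0$, and let $\phi$ be a solution of \eqref{Benard} which
satisfies \eqref{init}. Then for all observables, with $\Xi$ and $r$ defined by
\eqref{Xi},
\begin{gather}
\big|\E\big[F^k_{x_0}(\phi_T)\,\Xi(\phi_T)\big]\big|\le\bar C\,(1+r)^{-\gamma},
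\qquad\gamma=\frac14\,\frac{\e k^2}{K+\e k^2},\label{power}\\
\Big|\frac{\p}{\p x_0}\E\big[F_{x_0}(\phi_T)\,\Xi(\phi_T)\big]\Big|
\le\frac{\bar C}{\sqrt{\log(2+r)}} .\label{log}
\end{gather}
The constant $\bar C$ depends only on $\nu$, $\kappa$, the kernels, $\e$, $k$, $n$ and
upper bounds for finitely many $\cM_q(0)$. In particular it does not depend on $l$ or
$T$. For stationary solutions, $T$ can be omitted from the definition of $r$, and
$\bar C$ does not depend on the invariant measure.
\end{theorem}

\begin{proof}
By translation we may take $x_0=0$. We may also assume that $r\ge8s_0$, since both
left-hand sides are bounded by $\bar C$.

\smallskip\noindent\textbf{Step 1: Proof of \eqref{log}.}
The derivative in \eqref{log} equals $\E\Psi_s'(0)$ for every $s$. Proposition
\ref{key} and \eqref{vbar} bound its square by
\[
\frac{\bar C}s-\frac{8K_0}\e\,s\,\p_s\bar v(s,0),\qquad s_0\le s\le r/4 .
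\]
Integrating with respect to $ds/s$ and using $0\le\bar v\le\bar C$, we obtain
\eqref{log}.

\smallskip\noindent\textbf{Step 2: An inequality for oscillating functions.}
Let $f$ be a periodic function of class $C^1$ with no Fourier component in
$[-k/2,k/2]$. Then $\sigma_{k/2}*f=0$. The function
$\Sigma(x)=1_{\{x>0\}}-\int_{-\infty}^x\sigma_{1/2}$ is bounded and rapidly
decreasing, and the derivative of $\Sigma(k\,\cdot)$ is $\delta_0-\sigma_{k/2}$. Hence
$f=\Sigma(k\,\cdot)*f'$, and
\[
f(x)^2\le\frac{\|\Sigma\|_{L^1}}k\int_\R|\Sigma(k(x-y))|\,f'(y)^2\,dy .
\]
Let $w(x)=k\jb{kx}^{-2}$. Both $|\Sigma(-ky)|$ and $\int w(x)|\Sigma(k(x-y))|\,dx$ are
bounded by an absolute constant times $w(y)/k$. Therefore, for an absolute constant
$K_1$,
\begin{equation}\label{Bohr}
f(0)^2+\int_\R wf^2\,dx\le\frac{K_1}{k^2}\int_\R w\,(f')^2\,dx .
\end{equation}

\smallskip\noindent\textbf{Step 3: Proof of \eqref{power}.}
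Define $\Psi_s$, $v$ and $\bar v$ with $F^k$ in place of $F$. Then \eqref{Bohr} applies
to $f=\Psi_s$. Set
\[
v_*(s)=\int_\R w(x)v(s,x)\,dx,\qquad\bar v_*(s)=\int_\R w(x)\bar v(s,x)\,dx,\qquad
\ell=\frac K{\e k^2},
\]
where $K=4K_0K_1$. Take expected values in \eqref{Bohr}. For $|x|\le s$ we use
Proposition \ref{key}. For $|x|>s$ we use $\E\Psi_s'(x)^2\le\bar C$ and
$\int_{|x|>s}w\le2/(ks)$. Since $\bar v\ge v$ everywhere, this gives
\begin{equation}\label{hole}
\E\,\Psi_s(0)^2+v_*(s)\le\frac{\bar C}s+\ell\,\big(\bar v_*(s)-v_*(s)\big),\qquad
s_0\le s\le r/4 .
\end{equation}
Add $\bar v_*-v_*$ to both sides. By \eqref{vbar},
\[
\bar v_*(s)\le\frac{\bar C}s-2(\ell+1)\,s\,\bar v_*'(s).
\]
As $2\gamma=1/(2(\ell+1))\le1/2$, this inequality reads
$(s^{2\gamma}\bar v_*)'\le\bar Cs^{2\gamma-2}$, and the right-hand side is integrable at
infinity. Hence $\bar v_*(s)\le\bar Cs^{-2\gamma}$ for $s_0\le s\le r/4$. Using
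\eqref{hole} once more with $s=r/4$, we deduce
\[
\big|\E[F_0^k(\phi_T)\,\Xi(\phi_T)]\big|^2\le\E\,\Psi_s(0)^2\le\bar C\,r^{-2\gamma}.
\]
This is \eqref{power}. For a stationary solution, Remark \ref{stationary} provides
\eqref{init}, and we may take $T$ as large as we wish.
\end{proof}

The first consequence concerns the evolution of a periodic pattern. It applies in
particular when $\phi_0$ is a steady array of rolls. The bounds on $\cM_q(0)$ are then
independent of the number of rolls.

\begin{cor}[Melting of rolls]\label{melt}
Suppose that $l$ is a multiple of $l_0$, that the law of $\phi_0$ is invariant under
$\tau_{l_0}$, and that \eqref{init} holds. Let $k=2\pi/l_0$. Then for every observable
$F$,
\[
\sup_{x,y\in\R}\big|\E F_x(\phi_T)-\E F_y(\phi_T)\big|\le\bar C\,(1+T)^{-\gamma}.
\]
\end{cor}

\begin{proof}
The function $x\mapsto\E F_x(\phi_T)$ is $l_0$-periodic. Hence $\E F_x^k(\phi_T)$ is this
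function minus its mean value. It remains to apply \eqref{power} with $n=0$.
\end{proof}

Corollary \ref{melt} alone would allow a rigid pattern with a random phase or a random
wave number. The next result rules this out, because the supremum is taken inside the
expectation.

\begin{cor}[Absence of Bragg peaks]\label{Bragg}
Under the assumptions of Theorem \ref{main}, for every observable $F$ and $1\le L\le l$,
\[
\E\sup_{|p|\ge k}\Big|\frac1L\int_0^Le^{-ipx}F_x(\phi_T)\,dx\Big|^4
\le\bar C\,\big(1+\min(L,T)\big)^{-\gamma}.
\]
\end{cor}

\begin{proof}
Let $|p|\ge k$. Since $\hat\sigma_k(p)=0$, the integral
$\int_0^Le^{-ipx}\sigma_k(x-y)\,dx$ is the opposite of the integral over the complement
of $[0,L]$. It is therefore bounded by $\bar C(\vp_0(y)+\vp_L(y))$, uniformly in $p$.
Consequently, replacing $F$ by $F^k$ changes the supremum by at most $\bar C/L$ in
$L^4(\Omega)$.

Let $f(x)=1_{[0,L]}(x)F_x^k(\phi_T)$. For every $p$,
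\[
|\hat f(p)|^2\le\int_{-L}^L\Big|\int_\R f(x)f(x+a)\,dx\Big|\,da .
\]
Hence by Schwarz's inequality,
\[
\sup_p|\hat f(p)|^4\le2L\int_{-L}^L\int_0^L\int_0^Lf(x)f(x+a)f(y)f(y+a)\,dx\,dy\,da .
\]
By \eqref{power} with $n=3$ and $x_0=x$, the expected value of the integrand is at most
$\bar C$ times
\[
(1+T)^{-\gamma}+(1+d_l(a))^{-\gamma}+(1+d_l(y-x))^{-\gamma}+(1+d_l(y+a-x))^{-\gamma}.
\]
Since $L\le l$ and $\gamma\le1/4$, the integral of $(1+d_l)^{-\gamma}$ over an interval of
length $2L$ is at most $CL^{1-\gamma}$. The result follows.
\end{proof}

Finally, we let the width of the layer tend to infinity.

\begin{cor}[The infinite layer]\label{infinite}
Fix $\e\in(0,1]$. Let $l_j\to\infty$ and $T_j\to\infty$, and let $\phi^j$ be solutions of
\eqref{Benard} with period $l_j$. Suppose that for every $q$ their initial moments
$\cM_q(0)$ are bounded in $j$, as is the case for stationary solutions. Then the laws of
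$\phi^j_{T_j}$ are tight in $\cX$, and every limit point $\mathbb Q$ is translation
invariant. Moreover, for every observable $F$ and $\mathbb Q$-almost every $\phi$,
\[
\lim_{L\to\infty}\ \sup_{|p|\ge k}\Big|\frac1L\int_0^Le^{-ipx}F_x(\phi)\,dx\Big|=0
\qquad\text{for all }k>0 .
\]
\end{cor}

\begin{proof}
The set of fields which vanish on the plates and satisfy
$\int_S\jb x^{-3/2}|\nabla\phi|^2\le b$ is compact in $\cX$. Hence Theorem \ref{apriori}
gives tightness, as well as uniform integrability of the observables. By \eqref{log} with
$n=0$, $\int F_x\,d\mathbb Q$ does not depend on $x$. Observables determine probability
measures on $\cX$, so $\mathbb Q$ is translation invariant.

The supremum in Corollary \ref{Bragg} is a continuous function on $\cX$. Thus its fourth
moment under $\mathbb Q$ is at most $\bar CL^{-\gamma}$. By the Borel--Cantelli lemma it
tends to $0$ a.s.\ along $L_i=i^{2/\gamma}$. The random variable
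$L_i^{-1}\int_{L_i}^{L_{i+1}}|F_x|\,dx$ has a second moment of order $i^{-2}$, so it also
tends to $0$ a.s. This gives the convergence as $L\to\infty$. It remains to let $k$ run
through a sequence decreasing to $0$.
\end{proof}

\begin{remark}
For $\e=0$, a steady array of rolls violates all three corollaries. For fixed $l$ and $T$,
the solution issued from it converges to it as $\e\to0$. Hence the small noise limit does
not commute with the limit of a wide layer and a long time. We do not claim that the rate
in \eqref{power} is optimal; the phase diffusion heuristics suggest a faster decay for
stable rolls. The theorem concerns non-zero wave numbers only, and it does not assert
uniqueness of the limit $\mathbb Q$. Its extension to no-slip plates would require
substitutes for Theorem \ref{apriori} and Lemma \ref{feedback}, and we leave it open.
\end{remark}

\end{document}
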